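\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[1]{\smallskip\noindent\underline{Step #1:}}

\begin{document}
\title{Condensation of Quantum Coulomb Matter\\ with Many Spin States}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Stability of matter and the existence of its thermodynamic limit are classical theorems. Much less is known about why matter condenses. We prove a first-order transition between a dilute gas and a dense phase for fermionic electrons and classical point nuclei in three dimensions, interacting through the unmodified Coulomb potential. The electrons have a large but fixed number of spin states, split by a small Zeeman energy. The transition occurs at zero temperature and at all sufficiently low positive temperatures. In this regime the Madelung energy of the nuclei acts on the electrons as a van der Waals attraction, and the resulting mean-field functional has two uniform minimizers. The main work is to show that their coexistence survives without taking any limit in the parameters. To this end we cut equilibrium states along measured phase boundaries and glue the pieces back at a cost much smaller than the surface tension. Neither an expansion nor a detailed description of the two phases is needed.
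\end{abstract}

\tableofcontents

\section{Introduction}

Cold matter does not fill its container. At low mean density it separates into a condensed body and a dilute vapor, although Coulomb's force is the only one at work. The rigorous theory of quantum Coulomb systems explains why such a body does not collapse and why its free energy is extensive. It does not explain why the body forms. To our knowledge, no first-order transition has been established for electrons and nuclei in three dimensions. The purpose of this paper is to prove one when the electrons have many spin states. We first describe the model and the result.
\medskip

\noindent\textbf{Notation.} The particles live in a cube $\Lambda_L\subset\R^3$ of side $L$, with Dirichlet conditions. Electrons are fermions of mass $1/2$ and charge $-1$, with spin states $\sigma\in\{1,\dots,n\}$. Nuclei are classical points of charge $+1$. The temperature is $T\geq0$ and the Zeeman splitting is $h>0$.
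\medskip

\noindent\textbf{Coulomb model.} For nuclei at $R_1,\dots,R_M$, the Hamiltonian on the electronic Fock space is
\[
H=\sum_k(-\Delta_k+h\sigma_k)+\sum_{k<l}\frac1{|x_k-x_l|}-\sum_{k,m}\frac1{|x_k-R_m|}+\sum_{m<m'}\frac1{|R_m-R_{m'}|}\ .
\]
With $N$ the number of electrons, the pressure is
\begin{equation}\label{pressure}
P(\mu)=\lim_{L\to\infty}\frac T{L^3}\ln\sum_{M\geq0}\frac{z^M}{M!}\int_{\Lambda_L^M}\Tr e^{-(H-\mu N)/T}\,dR\ .
\end{equation}
At $T=0$ it is the limit of $-L^{-3}\inf(H-\mu N)$, where the nuclei are optimized as well. We fix the nuclear activity at the convenient value $z=h^{-6}$.
\medskip

\noindent\textbf{Mean-field model.} Suppose that the electrons form a uniform Fermi sea of density $\rho h^{-6}$, and that the nuclei arrange themselves optimally in this background. The energy per volume is then, for small $h$, about $h^{-8}(\kappa\rho^{7/5}-c_J\rho^{4/3})$. Here $\kappa=\frac57(15\pi^2)^{2/5}$, and $-c_J<0$ is the energy per volume of classical jellium at unit density, see (\ref{cJ}). Put
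\begin{equation}\label{constants}
\rho_*=\Big(\frac{5c_J}{6\kappa}\Big)^{15},\qquad \mu_*=-\frac{c_J}6\rho_*^{1/3},\qquad u_*=(15\pi^2\rho_*)^{2/5}.
\end{equation}
Then
\begin{equation}\label{well}
\mathcal W(\rho)=\kappa\rho^{7/5}-c_J\rho^{4/3}-\mu_*\rho
\end{equation}
is nonnegative and vanishes exactly at $\rho_-=0$ and $\rho_+=\rho_*$. The Fermi sea of density $\rho_*h^{-6}$ occupies about $u_*h^{-3}$ spin states.
\medskip

\noindent\textbf{Phase transition.} We prove that for every $\delta>0$ there are $h_0,t_0>0$ with the following property. If
\[
h\leq h_0,\qquad u_*h^{-3}\leq n\leq2u_*h^{-3},\qquad 0\leq T\leq t_0h^{-2},
\]
then the limit (\ref{pressure}) exists, and there is a chemical potential $\mu_c$ such that
\begin{equation}\label{result}
|h^2\mu_c-\mu_*|\leq\delta,\qquad P'(\mu_c-0)\leq\delta h^{-6},\qquad P'(\mu_c+0)\geq(\rho_*-\delta)h^{-6}.
\end{equation}
This is Theorem \ref{main}, written in the original units. The parameters $h$, $n$ and $T$ are fixed while $L\to\infty$.
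\medskip

The Fermi wavelength is of order $h$, whereas the distance between particles is of order $h^2$. The electron density thus varies only on regions containing $h^{-3}$ particles, as in a gas with a Kac potential of long range. This explains the mean-field model, but it does not prove (\ref{result}). At fixed $h$ the mean-field approximation has an error proportional to the volume, while a phase boundary costs only its area. Such an error could well round off the transition.

The rigorous theory of Coulomb matter starts with the stability theorems of Dyson and Lenard \cite{DL} and of Lieb and Thirring \cite{LT}. Lieb and Lebowitz \cite{LL} constructed the thermodynamic limit, and Hainzl, Lewin and Solovej \cite{HLS} extended this to further models, including classical nuclei with optimized positions. Dilute matter was shown to approach a mixture of ideal gases by Fefferman \cite{Fe}, by Conlon, Lieb and Yau \cite{CLY}, and by Graf and Schenker \cite{GS}. Lieb and Thirring \cite{LT86} proved that neutral clusters attract each other. None of these results gives a singularity of the pressure at fixed parameters. In physics, many fermion species have long been used to describe self-bound Coulomb liquids, see \cite{Co} and its references. The $\rho^{4/3}$ attraction also underlies Lieb's $N^{5/3}$ law for bosons \cite{L79}.

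For short-range forces, condensation in the Kac limit was proved by Lebowitz and Penrose \cite{LP}, and by Lieb \cite{L66} in the quantum case. Transitions of continuum particles without such a limit are known for specially designed classical interactions. Examples are due to Ruelle \cite{Ru}, to Lebowitz, Mazel and Presutti \cite{LMP}, and to the authors of the recent works \cite{HJLP,DR,OAI}.

The main new ingredient here is a Peierls-type argument that uses the mean-field approximation only near phase boundaries. We locate these boundaries by adaptive measurements and discard a neighborhood of them. The remaining pieces are inserted into equilibrium states of the same phase, and so are compared with the \emph{exact} free energy. We rely on the electrostatic inequalities of Baxter \cite{Ba} and Graf and Schenker \cite{GS}, on the sharp Lieb--Thirring inequality of Laptev and Weidl \cite{LW}, and on localization in Fock space \cite{HLS}. The averaging in Lemma \ref{jellium} follows ideas of Lewin, Lieb and Seiringer \cite{LLS}. Screening by modification of the electric field is familiar for classical systems \cite{PS,RS}.

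Section \ref{s2} sets up local energies, and Section \ref{s3} treats the mean-field model. Section \ref{s4} relates the two. Section \ref{s5} contains the gluing construction and Section \ref{s6} the proof of the phase transition. Three elementary lemmas are collected in Section \ref{s7}.

\begin{remark}[Scope of the result]
We make no claim for $n=2$, for quantum nuclei, or about the microscopic order of the dense phase.
\end{remark}

\begin{remark}[Role of the Zeeman splitting]
Summing over split spin levels turns the sum of negative eigenvalues into the sum of their squares, for which the sharp constant is known \cite{LW}. Without splitting one meets the functional studied in \cite{GLN}. Its analysis is tied to the three-dimensional Lieb--Thirring conjecture, and we do not treat this case.
\end{remark}

\section{States of Coulomb Systems}\label{s2}

\subsection{Units, States and Measurements}

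Put $a=h$ and $q=h^{-3}$. From now on lengths are measured in units of $h$, and energies and temperatures in units of $h^{-2}$. For a signed measure $\xi$ made of atoms and a bounded density, let
\[
D[\xi]=\frac12\iint_{x\neq y}\frac{\xi(dx)\xi(dy)}{|x-y|}\ ,
\]
and define $Y[\xi]$ in the same way with the Yukawa kernel $Y(x)=e^{-|x|}/|x|$. If $\nu=\sum_m\delta_{R_m}$ and $\xi=\nu-\sum_k\delta_{x_k}$, then
\[
H=\sum_k(-\Delta_k+\sigma_k/q)+aD[\xi],\qquad u_*q\leq n\leq2u_*q .
\]
The constants $C,c>0$ are universal unless they carry subscripts. The symbol $o(1)$ denotes a quantity that tends to zero as $q\to\infty$ and $T\to0$, with all auxiliary parameters fixed, uniformly in states and sets. We write $\Omega^t$ for the $t$-neighborhood of $\Omega$ in the maximum norm, and $d(t)=|t|+|t|^{4/3}$.

A state $\omega$ is a family $\omega(\nu)$ of positive number-conserving operators on Fock space. It is normalized by $\int\Tr\omega(\nu)\,d\nu=1$, where $d\nu=\sum_Mq^MdR/M!$. Its entropy is $S(\omega)=-\int\Tr\omega(\nu)\ln\omega(\nu)\,d\nu$. Set
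\[
G(\omega)=\E(H-\mu_*N)-TS(\omega),\qquad p_L(\lambda)=-\frac1{qL^3}\inf_{\omega\text{ in }\Lambda_L}\{G(\omega)-\lambda\E N\}.
\]
By the Gibbs variational principle, $qp_L(\lambda)$ is the finite-volume pressure at chemical potential $\mu_*+\lambda$. The infimum can be restricted to states with bounded particle numbers and finite kinetic energy, nuclear repulsion and entropy. Our estimates are applied only to such states. The trial states that we construct need only have finite energy.

Let $\rho_e=\sum_\sigma\rho_\sigma$, $\rho_n$ and $\tau$ be the mean densities of electrons, of nuclei and of kinetic energy $\sum_k|\nabla_k\psi|^2$. Put
\[
N(w)=\int w\rho_e,\qquad W(\Omega)=\int_\Omega(\tau+\rho_e+\rho_n+q).
\]
We identify sets with their indicator functions. Let $r_\nu(x)$ be the distance from $x$ to the nearest nucleus. We use the following bounds, where $H_0\geq1$ and $0\leq\theta\leq1$:
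\begin{gather}
S(\omega)\leq CW(\Omega)\quad\text{if $\omega$ is supported in $\Omega$},\label{Sbound}\\
q^{-2/3}\int_\Omega\rho_e^{5/3}\leq CW(\Omega^1),\qquad
\E\sum_{x_k\in\Omega}\Big(\frac a{r_\nu(x_k)}-H_0\Big)_+\leq CH_0^{-1/5}W(\Omega^1),\label{LT}\\
Y[\theta\xi]\geq-3\sum_k\theta(x_k)/r_\nu(x_k).\label{Baxter}
\end{gather}
The first follows by comparison with free particles, since $\Tr e^{\Delta_\Omega}\leq C|\Omega|$. The two bounds (\ref{LT}) are the Lieb--Thirring inequality \cite{LT} for a smoothly localized state. For the second one, use the fraction $H_0^{-1/5}$ of the kinetic energy and $n\int(a/|x|-H_0)_+^{5/2}\leq CH_0^{-1/2}$. Baxter's inequality \cite{Ba} states that $D[\xi]\geq-3\sum_k1/r_\nu(x_k)$. To get (\ref{Baxter}), keep each particle independently with probability $\theta$. Then apply the inequality in each cell of a Poisson tessellation by planes which leaves $x,y$ unseparated with probability $e^{-|x-y|}$.

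A \emph{measurement} is given by real functions $k_y$ of the configuration with $\int k_y^2dy=1$. The outcome $y$ produces the state $\omega_y\propto k_y\omega k_y$. After averaging over $y$, the law of the configuration is unchanged, and $\tau$ increases by $\E\sum_k\delta_{x_k}\int|\nabla_kk_y|^2dy$. If $y$ is a function $\Phi$ of the configuration plus Gaussian noise of variance $v$, the last integral equals $|\nabla_k\Phi|^2/(4v)$. If there are only two outcomes, then
\begin{equation}\label{bit}
S(\omega)\leq S(\E\,\omega_y)\leq\E S(\omega_y)+\ln2 ,
\end{equation}
because the averaged operation is unital.

\subsection{Local Energies}

Let $\varphi=Y*\xi$ and $\bE=-\nabla(|x|^{-1}-Y)*\xi$. Then $4\pi\xi=-\Delta\varphi+\varphi$ and $\dv\bE=\varphi$. For a weight $0\leq w\leq1$ define
\begin{gather*}
U(w)=\frac a2\E\iint_{x\neq y}w(x)Y(x-y)\xi(dx)\xi(dy),\qquad F(w)=\frac a{8\pi}\E\int w(\varphi^2+|\bE|^2),\\
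\cE(w)=\int w\Big(\tau+\sum_\sigma(\sigma/q-\mu_*)\rho_\sigma-\frac a2(\rho_e+\rho_n)\Big)+U(w)+F(w).
\end{gather*}
The function $\cE$ is linear in $w$, and $\cE(1)=\E(H-\mu_*N)$. Where there are no particles, it reduces to $F\geq0$.

Let $b$ be a large integer. The \emph{cells} are the cubes $Q_i=b(i+[0,1)^3)$, $i\in\mathbb Z^3$, and the distance between cells is $|i-i'|_\infty$. Fix a partition of unity $(\chi_i)$ made of translates of one function. We require that $\chi_i$ be supported in $Q_i^{b/4}$ and that $\sqrt{\chi_i}$ be smooth, with derivatives of order $k$ bounded by $C_kb^{-k}$. For a set $A$ of cells, let $\chi_A=\sum_{i\in A}\chi_i$, and let $|A|$ be its volume. Let $\partial A$ be the set of cells within distance $2$ of both $A$ and its complement. Since $|\nabla\sqrt{\chi_i}|^2\leq Cb^{-2}\sqrt{\chi_i}$, the first and second derivatives of $\sqrt{\chi_A}$ are bounded by $Cb^{-1}$ and $Cb^{-2}$.

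\begin{lemma}[A priori bounds]\label{apriori}
Let $q$ be large and $T$ small. If $(\varpi_i)$ is nonnegative and summable, and $\varpi_i\leq2\varpi_{i'}$ for adjacent cells, then
\[
\sum_i\varpi_i\big(W(Q_i)+F(Q_i)\big)\leq C\sum_i\varpi_i\cE(\chi_i)+Cqb^3\sum_i\varpi_i .
\]
For states in $\Lambda_L$ with $L\geq b$, one has $W(\Lambda_L)+F(\R^3)\leq C(G-\lambda\E N)+C_\lambda qL^3$.
\end{lemma}

\begin{proof}
Let $Q_i^*=Q_i^b$. Lemma \ref{fields}(i), (\ref{Baxter}) and (\ref{LT}) give
\[
U(\chi_i)\geq-3H_0N(Q_i^*)-CH_0^{-1/5}W(Q_i^*)-Cb^{-2}F(Q_i^*).
\]
By (\ref{LT}), $N(\Omega)\leq\varepsilon W(\Omega^1)+C_\varepsilon q|\Omega|$ for every $\varepsilon>0$. The identity $4\pi\int\chi_id\xi=\int\varphi(\chi_i-\Delta\chi_i)$ yields
\[
\int\chi_i\rho_n\leq N(\chi_i)+Cq^{-1/3}\big(qb^3+F(Q_i^*)\big).
\]
Sum these bounds with the weights $\varpi_i$. Choosing $H_0$ large and then $\varepsilon$ small, we can absorb the terms in $W$ and $F$. For the second claim, let $\varpi_i=1$ near $\Lambda_L$ and let it decay exponentially outside. Then use (\ref{Sbound}) and the bound on $N$.
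\end{proof}

\section{Mean-Field Models}\label{s3}

\subsection{Classical Jellium}

Divide the unit cube into $24$ congruent tetrahedra, and let $\triangle$ be one of them. Define
\begin{equation}\label{cJ}
c_J=-\liminf_{K\to\infty}\ \inf_\nu\frac{D[\nu-\one_{K\triangle}]}{|K\triangle|}\ ,
\end{equation}
where $\nu$ runs over all finite configurations in $K\triangle$, neutral or not. Tile space by copies of $K\triangle$ and apply a uniformly random rotation and translation. Let $h_K(x-y)$ be the probability that $x$ and $y$ lie in the same tile. Graf and Schenker \cite{GS} proved that
\begin{equation}\label{GS}
(1-h_K(x))/|x|\quad\text{is continuous and positive definite, with value $C/K$ at $0$.}
\end{equation}

\begin{lemma}[Bounds on the jellium energy]\label{jellium}
One has $0<c_J<\infty$. Let $\varepsilon>0$.

(i) For $K\geq1$, $\rho\geq0$ and all $\nu$, $D[\nu-\rho\one_{K\triangle}]\geq-C|K\triangle|d(\rho)$. For $K$ large, it is also at least $-|K\triangle|\big(c_J\rho^{4/3}+\varepsilon(1+\rho^{4/3})\big)$.

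(ii) For some arbitrarily large $K$, there is a point process in $K\triangle$ with constant intensity $\rho_*$ and finite entropy such that $\E D[\nu-\rho_*\one_{K\triangle}]\leq-|K\triangle|(c_J\rho_*^{4/3}-\varepsilon)$.
\end{lemma}

\begin{proof}
Let $\nu$ have $m$ points in $\Omega=K\triangle$. For $K\geq1$, smearing the points over unit balls as in \cite{LN} gives
\begin{equation}\label{Onsager}
D[\nu-\one_\Omega]\geq c(m-|\Omega|)^2/K-Cm\geq-CK^3.
\end{equation}
For $K\leq1$ the left side is at least $cm(m-1)/K-CK^2m\geq-CK^2$. Scaling gives the first claim in (i). The second follows from the first for small $\rho$, and from (\ref{cJ}) otherwise.

A Poisson process together with its neutralizing background has zero mean charge and zero mean energy. Put one uniform point in each unit lattice cube inside $\Omega$, and Poisson points in the remainder. This shows that $c_J>0$.

For (ii), fix $K$. Take $\Omega=K'\triangle$ with $K'\gg K$, and a configuration $\nu$ nearly attaining (\ref{cJ}). By (\ref{Onsager}), $m=|\Omega|+O(K'^2)$. Displace the points of $\nu$ independently by tiny uniform vectors, and add Poisson points of unit intensity outside $\Omega$. Look at this configuration through a window $K\triangle$ with uniform orientation and with position uniform in $\Omega'=\Omega^{CK}$. The resulting process $\nu'$ on $K\triangle$ has finite entropy and constant intensity $\rho'=1+(m-|\Omega|)/|\Omega'|$. By (\ref{GS}),
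\[
\E D[\nu'-\rho'\one_{K\triangle}]\leq\E D[\nu'-\one_{K\triangle}]\leq\frac{|K\triangle|}{|\Omega'|}\Big(\E D[\nu-\one_\Omega]+\frac{Cm}K\Big).
\]
Take $K$ and then $K'$ large, and rescale $\rho'$ to $\rho_*$.
\end{proof}

\subsection{The Mean-Field Energy Functional}

For a family $\gamma=(\gamma_s)_{s>0}$ of operators $0\leq\gamma_s\leq1$ on $L^2(\R^3)$, let $\rho_\gamma=\int\rho_{\gamma_s}ds$ and
\[
\mathcal M(\gamma)=\int_0^\infty\Tr(-\Delta+s-\mu_*)\gamma_s\,ds-c_J\int\rho_\gamma^{4/3}.
\]
Laptev and Weidl \cite{LW} proved that $\Tr(-\Delta-V)_-^2\leq\frac4{105\pi^2}\int V_+^{7/2}$. Since $\int_0^\infty(t+s)_-ds=t_-^2/2$, duality gives
\begin{equation}\label{LW}
\mathcal M(\gamma)\geq\int\mathcal W(\rho_\gamma).
\end{equation}
We need a version that also penalizes transitions between the two wells. For a cube $Q$, put
\[
\osc_Q(\eta)=\min_\pm\int_Qd(\eta-\rho_\pm).
\]
An \emph{$l$-cube} is a cube of integer side $l$ with integer corners.

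\begin{lemma}[Peierls condition]\label{Peierls}
If $\gamma$ has finite energy and $\rho_\gamma$ has compact support, then for all $\delta>0$ and $l$,
\[
\sum_{l\text{-cubes }Q}(\osc_Q(\rho_\gamma)-\delta)_+\leq C_{\delta,l}\,\mathcal M(\gamma).
\]
\end{lemma}

\begin{proof}
Let $\eta=\rho_\gamma$ and $V=\frac43c_J\eta^{1/3}$. Let $\gamma'_s$ be the negative spectral projection of $-\Delta+s-\mu_*-V$, and put $\rho=\rho_{\gamma'}$. The projections $\gamma'_s$ minimize the energy linearized at $\eta$. Together with (\ref{LW}) for $\gamma'$, this gives
\[
\mathcal M(\gamma)\geq\int\big(\mathcal W(\rho)+B\big),\qquad B=c_J\Big(\rho^{4/3}-\frac43\eta^{1/3}\rho+\frac13\eta^{4/3}\Big)\geq0 .
\]
Put $I=\int_{Q^1}(\mathcal W(\rho)+B)$. It suffices to show that $\osc_Q(\eta)\leq\delta+C_{\delta,l}I$. We have $\mathcal W(\rho)+B\geq c(\rho^{4/3}+\eta^{4/3})-C$, so $\osc_Q(\eta)\leq C_l(1+I)$. It remains to prove that $\osc_Q(\eta)\to0$ as $I\to0$.

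Write $\rho=\sum_j|\lambda_j|u_j^2$, where $(\lambda_j,u_j)$ are the negative eigenpairs of $-\Delta-\mu_*-V$. Testing the eigenvalue equations with $\theta^2u_j$, for a smooth cutoff $\theta$, gives
\[
\int_Q|\nabla\sqrt\rho|^2\leq C\int_{Q^1}(1+V)\rho\leq C_l(1+I).
\]
Along any sequence with $I\to0$, a subsequence of $\sqrt\rho$ therefore converges in $L^{8/3}(Q)$. The limit is an $H^1$ function with values in $\{0,\sqrt{\rho_*}\}$, hence a constant. Since $\int_QB\to0$, the functions $\eta$ converge in $L^{4/3}(Q)$ to the same constant as $\rho$.
\end{proof}

\section{From Coulomb to Mean-Field Models}\label{s4}

\subsection{The Electrons as a Background}

Let $r=\lceil q^{1/6}\rceil^{-1}$, and let $(\chi^r_\alpha)$ be our partition of unity rescaled to boxes of side $r$. The \emph{coarse density} is the random function $\bar\rho$ which equals $(qr^3)^{-1}\sum_k\chi_\alpha^r(x_k)$ on the box $\alpha$.

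\begin{lemma}[Measuring the coarse density]\label{density}
For bounded $\Omega$ there is a measurement that increases $\tau$ on average by at most $Cq^{-1/3}\rho_e\one_{\Omega^1}$, and such that $\rho_y=\rho_e(\omega_y)/q$ satisfies
\[
\E\int_\Omega d(\bar\rho-\rho_y)\leq Cr^{1/2}W(\Omega^2)/q .
\]
In particular, $\E\int_\Omega\bar\rho^{4/3}\leq CW(\Omega^2)/q$.
\end{lemma}

\begin{proof}
Measure $\bar\rho$ on every box meeting $\Omega$, with independent Gaussian noises of variance $r^2$. The increase of $\tau$ is at most $Cq^{-2}r^{-10}\rho_e$. On each box, $\bar\rho$ differs from $\E(\bar\rho|y)$ by at most $r$ in mean square. The function $\E(\bar\rho|y)$ is a local average of $\rho_y$ at scale $r$. Since $|\nabla\rho_e|\leq\rho_e+\tau$, its $L^1$ distance from $\rho_y$ is on average at most $CrW/q$. Interpolation with the $L^{5/3}$ bound (\ref{LT}) finishes the proof.
\end{proof}

From now on we use the random tiling by tetrahedra $\mathsf c$ congruent to $aK\triangle$, independent of the state. The symbol $\E$ includes the average over it. Put $v=q|\mathsf c|=|K\triangle|$, and let $g_{\mathsf c}$ be the value of a function $g$ at the barycenter of $\mathsf c$. Define
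\[
J_{\mathsf c}(\rho)=aD[(\nu-q\rho)\one_{\mathsf c}]=I_{\mathsf c}-\rho L_{\mathsf c}+\rho^2C_K,\qquad I_{\mathsf c}=aD[\nu\one_{\mathsf c}].
\]
By scaling, Lemma \ref{jellium} applies to $J_{\mathsf c}$. The number of nuclei in $\mathsf c$, and hence $L_{\mathsf c}\geq0$, is at most $C_K(1+\sqrt{I_{\mathsf c}})$. Therefore
\begin{equation}\label{Lip}
\rho\mapsto\min\{J_{\mathsf c}(\rho),jv\}\quad\text{is Lipschitz on $[0,\varrho]$, uniformly in $\nu$,}
\end{equation}
for fixed $K$, $j$ and $\varrho$.

\begin{proposition}[Replacing the electrons by their coarse density]\label{background}
Let $\varepsilon>0$, $K\geq1$ and $\varrho\geq j>0$, and put $\hat\rho=\min\{\bar\rho,\varrho\}$. Let $0\leq\theta\leq1$ be $1$-Lipschitz and supported in a bounded set $\Omega$. For $q$ large,
\[
a\E Y[\theta\xi]\geq\E\sum_{\mathsf c}\theta_{\mathsf c}^2\min\{J_{\mathsf c}(\hat\rho_{\mathsf c}),jv\}-C_\varepsilon q\E\int_\Omega(\bar\rho-\varrho/2)_+-C(\varepsilon+K^{-1})W(\Omega^2).
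\]
Consequently,
\begin{equation}\label{Madelung}
a\E Y[\theta\xi]\geq-c_Jq\,\E\int\theta^2\bar\rho^{4/3}-o(1)W(\Omega^2).
\end{equation}
\end{proposition}

\begin{proof}
\step1 Multiplication by $e^{-|x|}$ preserves positive definiteness. So (\ref{GS}) allows us to replace $aY[\theta\xi]$ by $\sum_{\mathsf c}U_{\mathsf c}$, where $U_{\mathsf c}=aY[\theta\xi\one_{\mathsf c}]$, with error $CW(\Omega)/K$. Let $n_{\mathsf c}$ be the number of electrons in $\mathsf c$, and let $P_{\mathsf c}(t)=\sum_{x_k\in\mathsf c}(a/r_\nu(x_k)-t)_+$. By (\ref{LT}), any fixed multiple of $\E\sum_{\mathsf c}P_{\mathsf c}(t)$ is an admissible error if $t$ is large enough. Fix $H_0\geq1$ with $H_0^{-1/5}\leq\varepsilon$. By (\ref{Baxter}),
\begin{equation}\label{crude}
U_{\mathsf c}\geq-3H_0n_{\mathsf c}\sup_{\mathsf c}\theta-3P_{\mathsf c}(H_0).
\end{equation}
This settles the tetrahedra with $\theta_{\mathsf c}\leq\varepsilon/(H_0+j)$, which we discard. In the others, $\theta(x)\theta(y)e^{-|x-y|}=\theta_{\mathsf c}^2(1+o(1))$.

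\step2 We choose large constants $n_0,H_1,I_0,H_2$, in this order. Let $\Psi_{\mathsf c}=0$ if $n_{\mathsf c}>n_0$, and $\Psi_{\mathsf c}=2jv$ if $n_{\mathsf c}\leq n_0$ and $I_{\mathsf c}>I_0$. In the remaining case, let $\Psi_{\mathsf c}$ be the Coulomb energy of $\mathsf c$, with $a/|x|$ replaced by $\min\{a/|x|,H_2\}$ in all terms involving an electron. In this last case the number of nuclei is bounded, and
\[
U_{\mathsf c}\geq\theta_{\mathsf c}^2\Psi_{\mathsf c}-C_{K,I_0}P_{\mathsf c}(H_2)-o(1).
\]
For the second case, let $r_1\leq r_2\leq\dots$ be the distances from a point $x$ to the nuclei in $\mathsf c$. The triangle inequality gives $I_{\mathsf c}\geq\sum_k(k-1)a/(2r_k)$. Hence $\sum_ka/r_k\leq16n_0a/r_\nu(x)+I_{\mathsf c}/(8n_0)$, and
\[
U_{\mathsf c}\geq\theta_{\mathsf c}^2(I_{\mathsf c}/4-32n_0^2H_1)-32n_0P_{\mathsf c}(H_1).
\]
Take $I_0=8jv+128n_0^2H_1$. Together with (\ref{crude}), this shows that, up to admissible errors,
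\[
U_{\mathsf c}\geq\tilde\Psi_{\mathsf c}:=\max\big\{\theta_{\mathsf c}^2\Psi_{\mathsf c}-3H_0n_{\mathsf c}\one_{n_{\mathsf c}>n_0},\ -3H_0n_{\mathsf c}\big\}.
\]

\step3 It remains to bound from below the mean of $\sum_{\mathsf c}\Xi_{\mathsf c}$, where
\[
\Xi_{\mathsf c}=\tilde\Psi_{\mathsf c}-\theta_{\mathsf c}^2\min\{J_{\mathsf c}(\hat\rho_{\mathsf c}),jv\}+8H_0v(\bar\rho_{\mathsf c}-\varrho/2)_+ .
\]
Use a randomly shifted grid of boxes of side $R=q^{-1/12}$. For tetrahedra within distance $3r$ of the grid faces we use $\Xi_{\mathsf c}\geq-3H_0n_{\mathsf c}-jv$. They contribute $O(r/R)W(\Omega^1)$.

The sum over the other tetrahedra of a box depends only on the particles in that box. By (\ref{Lip}), moving one electron changes it by a bounded amount. By Lemma \ref{resample}, at a total cost $O(R)W(\Omega^1)$, we may assume that the electrons of each box are independent and uniformly distributed.

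Let $\rho qR^3$ be their number. Then $n_{\mathsf c}$ is binomial with mean $\rho v$, while $\bar\rho_{\mathsf c}$ has mean $\rho$ and variance at most $C\rho/(qr^3)$. If $\rho\geq\varrho$, then
\[
\E\Xi_{\mathsf c}\geq v(-3H_0\rho-j+4H_0\rho)\geq0 .
\]
If $\rho<\varrho$, then $p=\mathbb P(n_{\mathsf c}>n_0)$ and $H_0\E(n_{\mathsf c}^2;n_{\mathsf c}>n_0)$ are uniformly small for large $n_0$. For $I_{\mathsf c}>I_0$ we get $\E\Psi_{\mathsf c}\geq jv$. For $I_{\mathsf c}\leq I_0$, and $H_2$ and $q$ large,
\[
\E\Psi_{\mathsf c}\geq J_{\mathsf c}(\rho)-pI_{\mathsf c}-\varepsilon v .
\]
The right side exceeds $jv$ once $I_{\mathsf c}$ exceeds a constant depending only on $K,j,\varrho,\varepsilon$. Below that constant, $pI_{\mathsf c}\leq\varepsilon v$ for large $n_0$. Thus $\E\Psi_{\mathsf c}\geq\min\{J_{\mathsf c}(\rho),jv\}-2\varepsilon v$ in both cases. By (\ref{Lip}), $\E\Xi_{\mathsf c}\geq-C\varepsilon v$. This proves the first claim, with $C_\varepsilon=8H_0$.

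For (\ref{Madelung}), take $j=1$ and $K$ large, and choose $\varrho$ with $C_\varepsilon(t-\varrho/2)_+\leq\varepsilon t^{4/3}$ for all $t\geq0$. Then use Lemmas \ref{jellium}(i) and \ref{density}.
\end{proof}

\subsection{Lower Bounds on Local Energies}

A \emph{labelling} gives each cell a sign $s_i$, with finitely many signs $+$. Let
\[
\zeta(x)=\big(1-\operatorname{dist}(x,\text{cells labelled }+)\big)_+ .
\]
A \emph{wall} is a face between two cells with different labels. Given a weight $w$, a wall is \emph{exposed} if $w<1$ somewhere within distance $2$ of it. Let $\mathfrak n(w)$ be the number of exposed walls. The \emph{seam cost} of a finite set $A$ of cells is
\[
\cC(A)=\sum_{i\in\partial A}\bigg\{\frac1{b^2q}\sum_k\frac{W(Q_k)}{(1+|i-k|)^6}+C_b\Big(\E\int_{Q_i}d(\bar\rho-\rho_{s_i})+\frac{F(Q_i)}q\Big)\bigg\},
\]
where $C_b$ is a sufficiently large constant. Note that $\cC(A)\geq b\,\#\partial A$. In a homogeneous state with the right labels, the cost per unit area is of order $1/b$.

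\begin{proposition}[Local coercivity]\label{coercive}
There is $\varepsilon_q=o(1)$ such that, for every finite $A$ and every labelling,
\[
X(A):=\cE(\chi_A)/q+C\cC(A)+Cb^2\mathfrak n(\chi_A)+\varepsilon_qW(A\cup\partial A)/q
\]
satisfies, for all $\delta>0$ and $l$,
\[
F(\chi_A)/q\leq X(A),\qquad\sum_{l\text{-cubes }Q\subset A\setminus\partial A}\E(\osc_Q(\bar\rho)-\delta)_+\leq C_{\delta,l}X(A).
\]
\end{proposition}

\begin{proof}
Let $w=\chi_A$. By Lemma \ref{fields}(i), $U(w)\geq a\E Y[\sqrt w\xi]-CF(\partial A)$. Apply (\ref{Madelung}) and then Lemma \ref{density}. Up to the terms added in $X(A)$, we find that $(\cE(w)-F(w))/q$ is at least the average over $y$ of
\begin{equation}\label{weighted}
\frac1q\int w\Big(\tau+\sum_\sigma(\sigma/q-\mu_*)\rho_\sigma\Big)-c_J\int w\rho_y^{4/3},
\end{equation}
evaluated in $\omega_y$.

For $(\sigma-1)/q<s\leq\sigma/q$, let $\gamma_s$ be the one-body density matrix of spin $\sigma$ in $\omega_y$. For $s>n/q$, let $\gamma_s=0$. We complete this family by a Fermi sea:
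\[
\gamma_s'=\sqrt w\gamma_s\sqrt w+\sqrt{w_0}\,\one(-\Delta+s<u_*)\sqrt{w_0},\qquad w_0=(1-w)\zeta^2.
\]
Then $0\leq\gamma_s'\leq1$ and $\rho_{\gamma'}=w\rho_y+w_0\rho_*$. Since $\mathcal W(\rho_*)=0$, the energy $\mathcal M(\gamma')$ exceeds (\ref{weighted}) by at most
\[
Cb^{-2}\int_{\partial A}\rho_y+\rho_*\int|\nabla\sqrt{w_0}|^2+c_J\int\Big(w\rho_y^{4/3}+w_0\rho_*^{4/3}-(w\rho_y+w_0\rho_*)^{4/3}\Big).
\]
Away from exposed walls, the last integrand vanishes outside $\partial A$, and it is at most $Cd(\rho_y-\rho_{s_i})$ on $Q_i\subset\partial A$. Near an exposed wall it may be larger by a constant, on a set of volume $Cb^2$. By Lemma \ref{density}, all three terms are again covered by $X(A)$. Enlarging $\varepsilon_q$ if necessary, we obtain
\[
X(A)\geq F(w)/q+\E\mathcal M(\gamma')+\E\int_{A\setminus\partial A}d(\bar\rho-\rho_y).
\]
On $A\setminus\partial A$ we have $\rho_{\gamma'}=\rho_y$. The claims follow from Lemma \ref{Peierls} and $d(t+t')\leq2d(t)+2d(t')$.
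\end{proof}

\section{Cutting and Gluing States}\label{s5}

\subsection{Cut States}

Given $b$, fix $K\geq b^2$ and a process as in Lemma \ref{jellium}(ii) with $\varepsilon=b^{-2}$. We call it the \emph{trial process}, and scale it to the tetrahedra $\mathsf c$. Its mean energy $\E J_{\mathsf c}(\rho_*)$ is written $-j_0v$. Thus $0<c_J\rho_*^{4/3}-b^{-2}\leq j_0\leq C$.

Electrons are cut by localization in Fock space \cite{HLS}. If $\sum_iw_i=1$, the isometry $f\mapsto(\sqrt{w_i}f)_i$ identifies the system with a family of subsystems. The $i$th marginal is the state \emph{localized by $w_i$}. Its one-body density matrix is $\sqrt{w_i}\gamma\sqrt{w_i}$.

Keeping nuclei independently of each other would lose a fixed fraction of the Madelung energy along the cut. We therefore correlate their fates. Fix a labelling and a tiling. Call $\mathsf c$ \emph{locked} if it lies in the union of the cells labelled $+$ and $J_{\mathsf c}(\rho_*)\leq j_0v$. Give each nucleus a uniform variable in $[0,1]$. All nuclei of a locked tetrahedron share one variable, and otherwise the variables are independent. Order the cells, and split $[0,1]$ into consecutive intervals $\mathcal I_i(x)$ of lengths $\chi_i(x)$. A nucleus at $x$ receives the color $i$ if its variable lies in $\mathcal I_i(x)$.

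The \emph{cut state} $\omega_A$ consists of the nuclei with colors in $A$, with these colors forgotten, and of the electrons localized by $\chi_A$. It depends on the labels only in $\partial A$. Averaging over the tiling, we set
\[
G_A(\omega)=\cE(\chi_A)-T\,\E S(\omega_A).
\]

\begin{lemma}[Entropy of cut states]\label{entropy}
Fix a state and a labelling.

(i) If finitely many sets $A_j$ partition the cells, then $G\geq\sum_jG_{A_j}$.

(ii) Let $A$ be an independent random set. Suppose that $\mathbb P(i\in A)=t$ whenever $\chi_i$ meets the support of the state, and that $\mathbb P(i\in A)\leq t$ otherwise. Then $\E G_A\leq tG+CT\,\E W(\partial A)$.
\end{lemma}

\begin{proof}
Coloring increases the entropy by the conditional entropy of the colors given $\nu$. So (i) follows from subadditivity.

For (ii), fix the tiling. The conditional entropy of the colors is a sum $\sum_{\mathsf c}H_{\mathsf c}$ of nonnegative terms. Let $S'_A$ be the entropy of the marginal on the subsystems $i\in A$, with colors retained. Strong subadditivity \cite{LR,HLS} and the chain rule give Shearer's inequality
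\[
\E S_A'\geq t\Big(S(\omega)+\sum_{\mathsf c}H_{\mathsf c}\Big).
\]
Forgetting the colors in $\mathsf c$ costs at most $H_{\mathsf c}$ if $\chi_A\equiv1$ on $\mathsf c$, an event of probability at most $t$. It costs nothing if $\chi_A\equiv0$ on $\mathsf c$, and at most a constant per nucleus otherwise. Finally, $\E\cE(\chi_A)\leq t\cE(1)$.
\end{proof}

\subsection{The Gluing Construction}

\begin{proposition}[Gluing]\label{glue}
Given $b$, let $q$ be large and $T$ small. Fix a labelling, finitely many states $\omega_j$, and finite sets $A_j$ at mutual distance at least $6$. Put $w_j=\chi_{A_j}$ and $w=\sum_jw_j$. Let $Z$ be the union of the sets $\partial A_j$ and of the cells labelled $+$ outside $\bigcup_jA_j$. Then there is a state $\omega'$, supported within distance $1$ of $Z\cup\bigcup_jA_j$, such that
\[
G(\omega')\leq\sum_jG_{A_j}(\omega_j)+Cq\mathcal R,\qquad\mathcal R=\sum_j\cC(A_j)+b\,\#Z+b^2\mathfrak n(w).
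\]
Its mean number of electrons differs from $\sum_jN_j(w_j)$ by at most $Cq(|Z|+\mathcal R)$.
\end{proposition}

\begin{proof}
\step1 We first screen the pieces. For each cell $i\notin A_j$ adjacent to $A_j$, the unit ball at its center is called a \emph{hole}. All $w_j$ vanish near the holes. Split
\[
R_j=-\varphi_j\Delta w_j-\bE_j\cdot\nabla w_j
\]
into parts $R_{ji}$ by assigning each point of its support to a nearest such cell. Then $R_{ji}$ lives in the block of $27$ cells around $i$, which lies in $\partial A_j$.

The integral $\Phi_i=\int R_{ji}$ is a sum of one-particle functions. Their gradients are at most $C_b(1+|x-bi|)^{-3}$. Measure the $\Phi_i$ with independent Gaussian noises of variance $q$, with outcomes $y_i$. The increase in kinetic energy is at most $q\cC(A_j)$.

Let $\psi_i$ be a translate of a fixed probability density with smooth square root, supported in the hole. Put particles of mean charge $e_i\psi_i$ into the hole, where $e_i=-y_i/4\pi$. If $e_i>0$ they are Poisson nuclei. If $e_i<0$ they form a Fermi sea with all $n$ spins, localized by a multiple of $\psi_i$. Their number, their one-body energy and the negative part of their entropy are at most $C(|e_i|+e_i^2/q)$. In the mean this is at most
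\[
C(a\E e_i^2+1/a)\leq C_b\big(F_j(\text{block})+q^{2/3}\big).
\]

The function $R_{ji}-\Phi_i\psi_i$ has integral zero. By solving a Neumann problem, we write it as the divergence of a field supported in the block, of $L^2$ norm at most $C_b\|R_{ji}\|_2$. Now apply Lemma \ref{fields}(ii). The fields belonging to different $j$ have disjoint supports, and each noise adds only a self-energy $Caq$. Hence
\begin{equation}\label{meancharge}
a\E D\Big[\sum_jw_j\xi_j+\sum_ie_i\psi_i\Big]\leq\sum_j\Big(U_j(w_j^2)+F_j(w_j)-\frac a2\int w_j(\rho_{e,j}+\rho_{n,j})+Cq\cC(A_j)\Big).
\end{equation}

\step2 We now pad the pieces with trial matter. Modify $\zeta$ within distance $1$ of the holes so that it vanishes on them, and let $w_0=(1-w)\zeta^2$. Let $\omega_0$ be the free Fermi sea of density $q\rho_*$ for $-\Delta+\sigma/q$, $\sigma\leq n$. Its one-body energy per volume, including the term $-\mu_*N$, is $q(c_J\rho_*^{4/3}+o(1))$. Outside the holes, define the electrons of $\omega'$ through the annihilation operators
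\[
\mathsf a(f)=\sum_{j\geq1}\mathsf a_j(\sqrt{w_j}f)+\mathsf a_0(\sqrt{w_0}f)+\mathsf a_{\rm vac}(\sqrt{1-w-w_0}f),
\]
in the product of the measured states, $\omega_0$ and a vacuum.

Keep the nuclei of $\omega_j$ with colors in $A_j$. Put an independent copy of the trial process in each tetrahedron. In a tetrahedron meeting the support of $w_j$, give the trial nuclei the shared variable if it is locked for $\omega_j$, and independent variables otherwise. Delete those whose color is in $A_j$. Finally, keep each remaining trial nucleus independently with probability $\zeta^2$. Given the original configurations and the $y_i$, the trial electrons and the trial nuclei both have mean density $q\rho_*w_0$. Their mean charges cancel, and the claim on the particle number follows.

\step3 By the localization formula and Step 1, the one-body energy of $\omega'$ is at most the sum of the $w_j$-weighted one-body energies of the $\omega_j$, plus
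\begin{equation}\label{trialkin}
qc_J\rho_*^{4/3}\int w_0+Cq\mathcal R .
\end{equation}
The Coulomb energy consists of the left side of (\ref{meancharge}), exchange terms, and nuclear covariance terms $\Delta_{\mathsf c}$. The exchange terms, including those between $\omega_j$ and $\omega_0$, are nonpositive, because $|x|^{-1}$ is positive definite.

Different tetrahedra are conditionally independent. For an unlocked one, $\Delta_{\mathsf c}=-w_{0,\mathsf c}^2j_0v+o(1)$. In a locked one away from holes, let $\beta(x)$ be the indicator that the shared variable has a color in $A_j$ at $x$. The nuclear charge minus its mean is then
\[
(1-\beta)(\nu_{\rm trial}-q\rho_*)+(\beta-w)(\nu_j-q\rho_*).
\]
The two terms are uncorrelated. Moreover $\E|\beta(x)-\beta(x')|\leq C|x-x'|$, and $I_{\mathsf c}$ is bounded. Put $\theta^2=w(1-w)$. For all tetrahedra inside the cells labelled $+$ and away from holes, locked or not, we obtain
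\begin{equation}\label{cov}
\Delta_{\mathsf c}=-(1-w_{\mathsf c})j_0v+\theta_{\mathsf c}^2\min\{J_{\mathsf c}(\rho_*),j_0v\}+o(1).
\end{equation}
The errors $o(1)$ occur only where $w$ or $w_0$ is not constant.

Now write $U_j(w_j^2)=U_j(w_j)-U_j(w_j(1-w_j))$. Apply Lemma \ref{fields}(i) and Proposition \ref{background} to $\sqrt{w_j(1-w_j)}$, with $\varepsilon=b^{-2}$, $j=j_0$ and $\varrho=\max\{j_0,2\rho_*\}$. This gives
\begin{equation}\label{minus}
-\sum_jU_j(w_j(1-w_j))\leq-\E\sum_{\mathsf c}\theta_{\mathsf c}^2\min\{J_{\mathsf c}(\hat\rho_{\mathsf c}),j_0v\}+Cq\mathcal R ,
\end{equation}
where each tetrahedron refers to the state whose seam it meets.

We add the covariance terms to (\ref{trialkin}) and (\ref{minus}). Where (\ref{cov}) holds, the leading terms cancel. By (\ref{Lip}), what remains is at most
\[
v\big(2b^{-2}\one_{w_{\mathsf c}<1}+C_b\theta_{\mathsf c}^2|\bar\rho_{\mathsf c}-\rho_*|\big).
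\]
In the other tetrahedra, Lemma \ref{jellium}(i) bounds the sum by $Cv(\one_{w_0\not\equiv0}+\theta_{\mathsf c}^2d(\bar\rho_{\mathsf c}))$. These tetrahedra contribute only in cells of $\partial A_j$ labelled $-$, near exposed walls, or near holes. All the remainders are covered by $Cq\mathcal R$. Thus
\[
\E_{\omega'}(H-\mu_*N)\leq\sum_j\cE_j(w_j)+Cq\mathcal R .
\]

\step4 It suffices to show that $S(\omega')\geq\sum_j\E S((\omega_j)_{A_j})-C_bq\mathcal R$, and to take $T\leq1/C_b$. By concavity we may fix the tiling. Let $A_j^-$ be the set of cells all of whose neighbors lie in $A_j$. Let $\omega_j^\flat$ consist of the kept nuclei of $\omega_j$ and of its electrons localized by $\chi_{A_j^-}$. Subadditivity and (\ref{Sbound}) give
\[
S((\omega_j)_{A_j})\leq S(\omega_j^\flat)+CW_j(\partial A_j).
\]
Localize the electrons of $\omega'$ by $\sum_j\chi_{A_j^-}$. By the Araki--Lieb inequality at fixed nuclei and (\ref{Sbound}), this changes the entropy by at most $C_bq\mathcal R$. The resulting state is the product of the measured $\omega_j^\flat$, together with added nuclei.

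An averaged Gaussian measurement is a mixture of conjugations by one-body unitary multiplication operators. These commute with localization, so the measurement does not lower $S(\omega_j^\flat)$. The conditional entropy of the added nuclei can only decrease if we also condition on the original nuclei, the shared variables and the $y_i$. For the trial process, coloring and subadditivity show that deleting points lowers the entropy by at most $v$ per tetrahedron. By Step 1, the conditional entropy of the added nuclei is therefore at least $-C_bq\mathcal R$. Forgetting which nuclei were added costs at most $\ln2$ per nucleus in the seams.
\end{proof}

\subsection{Comparison with the Exact Free Energy}

\begin{corollary}[Thermodynamic limit and almost minimizers]\label{limit}
For $q$ large and $T$ small, $p(\lambda)=\lim_Lp_L(\lambda)$ exists and is finite for all $\lambda$. Its Legendre transform $f$ satisfies $|f|\leq o(1)$ on $(0,\rho_*)$. For $\rho$ in this interval, there are states in $\Lambda_L$ with $\E N=\rho qL^3$ and $G/(qL^3)\to f(\rho)$. For large $L$ they satisfy $W(\Lambda_L)\leq CqL^3$ and, for fixed $\delta$ and $l$,
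\begin{equation}\label{flat}
F(\R^3)/q+\sum_{l\text{-cubes }Q\text{ meeting }\Lambda_L}\E(\osc_Q(\bar\rho)-\delta)_+\leq o(1)L^3.
\end{equation}
\end{corollary}

\begin{proof}
By Lemma \ref{apriori}, $p_L(\lambda)$ is bounded, and almost minimizers have $W(\Lambda_L)+F(\R^3)=O(L^3)$. Label all cells $-$, and consider the cubes $A\supset\Lambda_L$ whose boundary is at distance between $\sqrt L/2$ and $\sqrt L$ from $\Lambda_L$. By averaging, one of them has $\cC(A)=O(L^{5/2})$. We call it an \emph{outer cut}. It satisfies $G_A\leq G$. Gluing translates of this piece into a much larger cube gives $\liminf p_L\geq\limsup p_L$.

Next apply Proposition \ref{glue} with no pieces and with the inner cells of $\Lambda_L$ labelled $+$. We get a state whose density tends to $q\rho_*$, with $G\leq Cq(b^{-2}L^3+L^2)$. Since $b$ is arbitrary, mixing with the vacuum shows that $f\leq o(1)$ on $(0,\rho_*)$.

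The infimum of $G/(qL^3)$ at fixed mean density is convex, and its Legendre transform is $p_L$. It therefore converges to $f$ on $(0,\rho_*)$. For almost minimizers, Lemma \ref{apriori} gives the bound on $W$. Proposition \ref{coercive} for an outer cut, together with (\ref{Sbound}), gives $f\geq-o(1)$ and (\ref{flat}).
\end{proof}

Fix $0<\delta<\rho_*/4$. Let $l_-$, $l_0$ and $l_+$ be supporting lines of $f$ at $\delta$, $\rho_*/2$ and $\rho_*-\delta$. By convexity and Corollary \ref{limit}, their coefficients are $o(1)$. For a line $l(\rho)=\alpha+\lambda\rho$, write
\[
l[A]=\alpha|A|+\lambda N(\chi_A)/q .
\]
The next bound has no error proportional to the volume.

\begin{proposition}[Pieces of one phase]\label{piece}
Let $\delta\leq\delta_b$, with $q$ large and $T$ small. For every state, every finite $A$, every labelling and both signs,
\[
G_A/q\geq l_\pm[A]-C\cC(A)-Cb^2\#\{i\in\partial A:s_i\neq\pm\}.
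\]
\end{proposition}

\begin{proof}
Write $l_\pm(\rho)=\alpha+\lambda\rho$, so that $\alpha=-p(\lambda)$. Let $\tilde\omega$ be an almost minimizer in a huge cube $\Lambda_{L'}$, at the density where $l_\pm$ touches $f$. By (\ref{flat}) with $l=1$, its mean density forces all but a fraction $C\delta$ of the unit cubes to be closer to $\rho_\pm$ than to $\rho_\mp$, on average. Hence
\begin{equation}\label{bgflat}
F(\R^3)/q+\E\int_{\Lambda_{L'}}d(\bar\rho-\rho_\pm)\leq C\delta L'^3 .
\end{equation}

Repeat the pair consisting of the given state and $A$ periodically, with a large period of $P$ cells. Shift the array uniformly by a multiple of $b$, and retain the copies within distance $bP$ of $\Lambda_{L'}$. Let $A'$ consist of the cells of an outer cut for $\tilde\omega$ that are at distance at least $8$ from all copies. Each cell near the support of $\tilde\omega$ belongs to $A'$ with the same probability $1-t$, where
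\[
t(bP)^3=|A|+O(b^3\#\partial A).
\]
Keep the given labels on the copies of $\partial A$. Label $\pm$ all other cells within distance $12$ of a copy, and label $-$ the rest. Every exposed wall then touches a cell of some copy of $\partial A$ with $s_i\neq\pm$. The cut state $\tilde\omega_{A'}$ is the one obtained from the constant label $\pm$ near $\Lambda_{L'}$, so Lemma \ref{entropy}(ii) applies to it.

A cell belongs to the inner part of $\partial A'$ with probability at most $C\#\partial A/P^3$. By (\ref{bgflat}), the mean seam cost of $\tilde\omega$ per copy is thus at most
\[
C(b+C_bb^3\delta)\,\#\partial A\leq Cb\,\#\partial A ,
\]
up to terms that vanish as $L'\to\infty$.

Glue $(\tilde\omega,A')$ and the copies by Proposition \ref{glue}. The result lives in a cube of volume $L'^3+O(L'^{5/2})$. Its value of $(G-\lambda\E N)/q$ per volume is therefore asymptotically at least $\alpha$. Averaging over the shift and letting $L'\to\infty$, we get
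\[
\alpha\leq(1-t)\alpha+\frac{(G_A-\lambda N(\chi_A))/q+C\cC(A)+Cb^2\#\{i\in\partial A:s_i\neq\pm\}}{(bP)^3}\ .
\]
Here we used $|\lambda|\leq b^{-2}$. Since also $|\alpha|\leq b^{-2}$, the claim follows.
\end{proof}

\section{Phase Coexistence}\label{s6}

\subsection{Measuring the Phases}

Fix a smooth probability density $\phi$ supported in the ball of radius $1/2$. Fix also a smooth function $g$ with values in $[0,1]$, equal to $0$ on $[0,\rho_*/3]$ and to $1$ on $[2\rho_*/3,\infty)$. Define
\[
m(x)=g\Big(q^{-1}\sum_k\phi(x-x_k)\Big),\qquad\mathfrak p(\Omega)=\int_\Omega\big(|\nabla m|+m(1-m)\big).
\]
The argument of $g$ differs from $\phi*\bar\rho(x)$ by at most $Cr\int_{|y-x|\leq1}\bar\rho$. So there is a universal $\delta_0>0$ with the following property. If $Q$ is an $l$-cube and $\osc_{Q^1}(\bar\rho)\leq2\delta_0$, then $m$ is constant on $Q$, equal to $1$ or $0$ according to the minimizing sign. For unit cubes we deduce
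\begin{equation}\label{perimeter}
\mathfrak p(Q)\leq C(\osc_{Q^1}(\bar\rho)-\delta_0)_+ .
\end{equation}

Let $m_Q$ be the average of $m$ over $Q$. Let $\vartheta$ be smooth, with $\vartheta=0$ below $1/3$ and $\vartheta=\pi/2$ above $2/3$. The \emph{sign} $s_Q$ is the outcome of the measurement
\[
k_+=\sin\vartheta(m_Q),\qquad k_-=\cos\vartheta(m_Q).
\]
The signs of all cubes have a joint law with the configuration, and they are conditionally independent given it. Since $|\nabla\phi|^2\leq C\phi$, we have $\sum_k|\nabla_km_Q|^2\leq C/q$. By (\ref{bit}), measuring one sign raises $G$ on average by at most $C/q+T\ln2$. The definition of $\delta_0$ also gives, almost surely,
\begin{equation}\label{rightsign}
\int_Qd(\bar\rho-\rho_{s_Q})\leq C_l\osc_{Q^1}(\bar\rho).
\end{equation}

Let $\ell$ be a multiple of $b$, and call the cubes of the grid $\ell\mathbb Z^3$ \emph{blocks}. If $\Omega$ is a block or a union of two adjacent blocks, Poincar\'e's inequality gives $m_\Omega(1-m_\Omega)|\Omega|\leq C\ell\,\mathfrak p(\Omega)$. A sign $+$ implies an average of at least $1/3$, and a sign $-$ an average of at most $2/3$. Therefore, almost surely,
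\begin{gather}
\mathfrak p(\Omega\cup\Omega')\geq c\ell^2\quad\text{for adjacent blocks with }s_\Omega\neq s_{\Omega'},\label{gain}\\
b^3\#\{i:Q_i\subset\Omega,\ s_{Q_i}\neq s_\Omega\}\leq C\ell\,\mathfrak p(\Omega)\quad\text{for every block }\Omega.\label{minority}
\end{gather}

Let $\Lambda_L$ be a union of blocks, and let $\omega$ be a state in $\Lambda_L$. All blocks outside $\Lambda_L$ have sign $-$. Fix $\eta>0$ and measure signs of blocks by the procedure of Lemma \ref{explore}. Its outcome $O$ determines a state $\omega_O$, a set $\Gamma$ of faces between blocks of opposite measured signs, and predicted signs $\hat s$. The prediction changes exactly across $\Gamma$, and
\begin{equation}\label{outcome}
\mathbb P(s_\Omega\neq\hat s_\Omega\,|\,O)\leq\eta\quad\text{for all blocks},\qquad\E G(\omega_O)\leq G(\omega)+C_\eta\E\#\Gamma .
\end{equation}

\subsection{The Cost of Phase Boundaries}

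Fix $O$ and a constant $M\geq20$. Let $\Gamma'$ be $\Gamma$ together with the faces on the boundary of $\Lambda_L$, and let $x_{\mathsf f}$ be the center of a face $\mathsf f$. Define
\[
\varpi_i=\min\Big\{1,\ 32\sum_{\mathsf f\in\Gamma'}\Big(1+\frac{|bi-x_{\mathsf f}|}{M\ell}\Big)^{-5}\Big\},\qquad\mathcal V=b^3\sum_i\varpi_i\leq C(M\ell)^3\#\Gamma'.
\]
Then $\varpi=1$ near $\Gamma'$, and
\begin{equation}\label{weights}
|\ln\varpi_i-\ln\varpi_k|\leq\frac{Cb|i-k|}{M\ell},\qquad\sum_i\frac{\varpi_i}{(1+|i-k|)^6}\leq C\varpi_k .
\end{equation}
For $t$ uniform in $(0,1)$, let $A_0=\{i:\varpi_i>t\}$. The remaining cells form three sets, far from each other. These are the sets $A_\pm$ of cells inside $\Lambda_L$ with $\hat s=\pm$, and the set $A_\infty$ of cells outside $\Lambda_L$.

\begin{proposition}[Positive surface tension]\label{tension}
Choose $M$ large, $b$ large, $\delta$ small, $\eta$ small and $\ell$ large, in this order. Then, for $q$ large and $T$ small,
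\[
\frac{G(\omega_O)}q-L^3l_0\Big(\frac{N(1)}{qL^3}\Big)\geq\sum_\pm\E_t(l_\pm-l_0)[A_\pm]+c\ell^2\#\Gamma-CL^2 ,
\]
where all densities are those of $\omega_O$.
\end{proposition}

\begin{proof}
\step1 Given $t$, measure the signs of the cells in $\partial A_0$ and use them as labels. Label all other cells by $\hat s$. Every exposed wall of $\chi_{A_0}$ touches a \emph{wrong} cell, that is, a cell of $\partial A_0$ whose label differs from $\hat s$. On average, this measurement changes $G$ by at most $C\#\partial A_0$, and each $W(Q_i)$ by at most $C/q$. It does not change the law of the configuration.

In this proof, $\E$ includes the average over $t$ and these outcomes. Put
\[
\mathcal X=\E X(A_0),\qquad\mathcal K=\E\big(\cC(A_0)+b^2\#\{\text{wrong cells}\}\big),\qquad\mathcal U=\sum_i\varpi_iW(Q_i)/q .
\]
By (\ref{weights}), a cell $i$ and its neighbors lie in $A_0\setminus\partial A_0$ with probability at least $c\varpi_i$. Proposition \ref{coercive} and (\ref{perimeter}) therefore give
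\begin{equation}\label{control}
\sum_i\varpi_i\E\mathfrak p(Q_i)\leq C\mathcal X,\qquad\sum_i\varpi_i\Big(\E(\osc_{Q_i^1}(\bar\rho)-\delta)_++\frac{F(Q_i)}q\Big)\leq C_{b,\delta}\mathcal X .
\end{equation}
The first constant is universal. By (\ref{gain}), $\ell^2\#\Gamma\leq C\mathcal X$. With $\mathcal X'=\mathcal X+L^2$, this and Lemma \ref{apriori} yield
\begin{equation}\label{volume}
\mathcal V\leq CM^3\ell\,\mathcal X',\qquad\mathcal U\leq C(\mathcal X+\mathcal V)\leq CM^3\ell\,\mathcal X'.
\end{equation}

\step2 By (\ref{weights}), $\mathbb P(i\in\partial A_0)\leq Cb\varpi_i/(M\ell)$. We bound the three parts of $\mathcal K$ in turn. For the terms in $W$ we use (\ref{weights}). For the terms multiplied by $C_b$ we use (\ref{rightsign}) and (\ref{control}). For the wrong cells we use (\ref{minority}), (\ref{outcome}) and (\ref{control}). This gives
\[
\mathcal K\leq\frac{C\,\mathcal U}{bM\ell}+\frac{C_b\delta\mathcal V+C_{b,\delta}\mathcal X}{M\ell}+\frac{C(\eta\mathcal V+\ell\mathcal X)}{M\ell}\ .
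\]
By (\ref{volume}),
\[
\mathcal K\leq\Big(\frac CM+\frac{CM^2}b+C_bM^2\delta+CM^2\eta+\frac{C_{b,\delta}}\ell\Big)\mathcal X'.
\]
With the stated order of choices, the bracket is as small as we wish.

\step3 Apply Lemma \ref{entropy}(i) to $A_0,A_+,A_-,A_\infty$. The last piece contains no particles, so $G_{A_\infty}\geq0$. Since $\partial A_\pm\subset\partial A_0$, Proposition \ref{piece} gives
\[
\E G_{A_\pm}/q\geq\E l_\pm[A_\pm]-C\mathcal K .
\]
By (\ref{Sbound}) and the definition of $X$,
\[
\E G_{A_0}/q\geq\mathcal X-C\mathcal K-o(1)\,\mathcal U .
\]
The coefficients of $l_0$ are $o(1)$, so $L^3l_0(N(1)/qL^3)$ differs from $\sum_\pm\E l_0[A_\pm]$ by $o(1)\,\mathcal U$. By Step 2 and (\ref{volume}), all the errors add up to at most $\mathcal X'/2$. The claim follows from $\mathcal X\geq c\ell^2\#\Gamma$.
\end{proof}

\subsection{The First-Order Transition}

\begin{theorem}[Condensation]\label{main}
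For every $\delta\in(0,\rho_*/4)$ there are $q_0,T_0>0$ with the following property. If $q\geq q_0$, $u_*q\leq n\leq2u_*q$ and $0\leq T\leq T_0$, then $f$ is affine on $[\delta,\rho_*-\delta]$. Its slope $\lambda_c$ satisfies $|\lambda_c|\leq\delta$, and
\[
p'(\lambda_c-0)\leq\delta,\qquad p'(\lambda_c+0)\geq\rho_*-\delta .
\]
\end{theorem}

\begin{proof}
We may decrease $\delta$. Choose the parameters as in Proposition \ref{tension}, with $\eta$ also a small multiple of $\delta$ or less. Let $\omega$ be an almost minimizer in $\Lambda_L$ at density $\rho_*/2$, and measure it as above. Average Proposition \ref{tension} over $O$. For large $q$, the measurement cost $C_\eta\E\#\Gamma/q$ from (\ref{outcome}) is absorbed by $c\ell^2\E\#\Gamma$. Since $l_0$ touches $f$ at $\rho_*/2$, we obtain
\begin{equation}\label{final}
\limsup_{L\to\infty}\ \sum_\pm\frac{V_\pm}{L^3}\,(l_\pm-l_0)\Big(\frac{N_\pm}{V_\pm}\Big)\leq0,\qquad V_\pm=\E|A_\pm|,\quad N_\pm=\E N(\chi_{A_\pm})/q .
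\end{equation}

We now locate $V_\pm$ and $N_\pm$. By (\ref{gain}), (\ref{perimeter}) and (\ref{flat}), $\E\#\Gamma\leq o(1)L^3$. Hence $\E\mathcal V\leq o(1)L^3$ for large $L$. The tolerance in (\ref{flat}) is arbitrary, so (\ref{rightsign}) and (\ref{outcome}) give
\[
\E\int_{\Lambda_L}|\bar\rho-\rho_{\hat s}|\leq(\rho_*\eta+o(1))L^3 .
\]
The mean density is $\rho_*/2$. It follows that
\[
V_\pm=\big(\tfrac12+O(\eta)+o(1)\big)L^3,\qquad N_\pm/V_\pm=\rho_\pm+O(\eta)+o(1).
\]
In particular $V_\pm\geq L^3/4$, $N_+/V_+\geq\rho_*-\delta$ and $N_-/V_-\leq\delta$.

The function $l_+-l_0$ is nondecreasing, and $l_--l_0$ is nonincreasing. So (\ref{final}) implies
\[
(f-l_0)(\rho_*-\delta)+(f-l_0)(\delta)\leq0 .
\]
Both terms are nonnegative, hence zero. By convexity, $f=l_0$ on $[\delta,\rho_*-\delta]$. The slope of $l_0$ is $o(1)$, and the subdifferential of $p$ at this slope contains the whole interval.
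\end{proof}

In the original units, $P(h^{-2}(\mu_*+\lambda))=h^{-8}p(\lambda)$. This proves (\ref{result}).

\section{Appendix}\label{s7}

\subsection{Localization of Electrostatic Energies}

\begin{lemma}[Localized fields]\label{fields}
Let $\xi$ be a finite sum of unit point charges of either sign, at distinct points $z_k$. Put $u(w)=\frac12\iint_{x\neq y}w(x)Y(x-y)\xi(dx)\xi(dy)$.

(i) For $\theta\in W^{2,\infty}$,
\[
Y[\theta\xi]\leq u(\theta^2)+C\big\||\nabla\theta|+|\Delta\theta|\big\|_\infty^2\int_{\operatorname{supp}\nabla\theta}\varphi^2 .
\]

(ii) Let $w=\chi_A$ with $A$ finite, and let $\psi$ be a bounded density supported where $w=0$. Suppose that $\bE'\in L^2$ is supported in $\partial A$ and satisfies $\dv\bE'=4\pi\psi-\varphi\Delta w-\bE\cdot\nabla w$. Then
\[
D[w\xi+\psi]\leq u(w^2)-\frac12\sum_kw(z_k)^2+\frac1{8\pi}\int w^2(\varphi^2+|\bE|^2)+C\int_{\partial A}(\varphi^2+|\bE|^2+|\bE'|^2).
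\]
For several such systems with disjoint sets $A\cup\partial A$, the sum of the right sides bounds the energy of the total charge.
\end{lemma}

\begin{proof}
First smear the charges over small balls. We have
\[
\int\big(|\nabla(\theta\varphi)|^2+\theta^2\varphi^2\big)=4\pi\int\theta^2\varphi\,d\xi+\int|\nabla\theta|^2\varphi^2 .
\]
Let $\mathsf k=2\nabla\theta\cdot\nabla\varphi+\varphi\Delta\theta=2\dv(\varphi\nabla\theta)-\varphi\Delta\theta$. Then
\[
4\pi\theta\xi=(1-\Delta)(\theta\varphi)+\mathsf k,\qquad\int\theta\varphi\,\mathsf k=-\int|\nabla\theta|^2\varphi^2 .
\]
Hence $8\pi Y[\theta\xi]=\|4\pi\theta\xi\|_{H^{-1}}^2\leq4\pi\int\theta^2\varphi\,d\xi+\|\mathsf k\|_{H^{-1}}^2$. As the balls shrink, the self-energies on the two sides cancel. This proves (i).

For (ii), take $\theta=w$ and put $\tilde\bE=w\bE+2\varphi\nabla w+\bE'$. Then $\dv\tilde\bE=w\varphi+\mathsf k+4\pi\psi$. The field $-\nabla(w\varphi)+\tilde\bE$ is supported in $A\cup\partial A$ and has divergence $4\pi(w\xi+\psi)$. Its squared norm bounds $8\pi D[w\xi+\psi]$ from above. By the identities above, this squared norm is at most
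\[
4\pi\int w^2\varphi\,d\xi+\int w^2\varphi^2+\int|\tilde\bE|^2 .
\]
The Coulomb and Yukawa self-energies of a unit charge differ by $1/2$ in the limit of small balls. Fields with disjoint supports have additive squared norms.
\end{proof}

\subsection{Elementary Probabilistic Results}

The next lemma is a simple transport--information inequality, in the spirit of \cite{GLWY}.

\begin{lemma}[Resampling]\label{resample}
Let $Q$ be a cube of side $R$. Let $\Xi$ be a function of the nuclei and of the electron positions in $Q$, which changes by at most $c_0$ when one electron is moved inside $Q$. If these electrons are replaced by equally many independent uniform points, then $\E\Xi$ changes by at most $Cc_0RW(Q)$.
\end{lemma}

\begin{proof}
Condition on the nuclei, on which electrons lie in $Q$, and on the positions of the others. Let $\mathsf p$ be the conditional density of the electrons in $Q$, and let $\mathrm{Av}_k$ average over the $k$th position. Resampling one electron at a time changes the mean by at most
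\[
c_0\sum_k\|\mathsf p-\mathrm{Av}_k\mathsf p\|_1\leq Cc_0R\sum_k\|\nabla_k\mathsf p\|_1 .
\]
Since $|\nabla_k|\psi|^2|\leq|\psi|^2+|\nabla_k\psi|^2$, the mean of the last sum is at most $\int_Q(\rho_e+\tau)$.
\end{proof}

\begin{lemma}[Adaptive exploration]\label{explore}
Let $(s_\Omega)$ be random signs on the blocks, equal to $-$ outside a fixed cube, and let $\eta>0$. There is an adaptive procedure that inspects finitely many signs and whose outcome $O$ determines signs $\hat s$, equal to $-$ outside the cube, with the following properties.

(i) The set $\Gamma$ of faces across which $\hat s$ changes consists of faces between inspected blocks of opposite signs.

(ii) $\mathbb P(s_\Omega\neq\hat s_\Omega\,|\,O)\leq\eta$ for every block.

(iii) The mean number of inspections is at most $(C+1/\eta)\E\#\Gamma$.
\end{lemma}

\begin{proof}
Consider the faces between blocks of opposite signs. Their components, for the relation of sharing an edge, are the \emph{contours}. Each contour is a cycle modulo $2$, and so it bounds a finite set of blocks, its interior. A block has sign $+$ exactly when it lies inside an odd number of contours. Once one face of a contour is known, the whole contour can be revealed with at most $C$ inspections per face. At each stage, let $\Gamma$ be the union of the revealed contours, and define $\hat s$ by the same parity rule.

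As long as some block $\Omega$ violates (ii), inspect the first such block. Call this a \emph{trial}, and a \emph{success} if $s_\Omega\neq\hat s_\Omega$. After a success, $\Omega$ lies inside an unrevealed contour. Inspect the successive blocks of a horizontal ray starting at $\Omega$, and reveal every new contour met. Stop at the first new contour with $\Omega$ in its interior.

If this takes $k$ steps, then the first $k$ blocks of the ray lie inside that contour. Vertical rays from these blocks meet it in distinct faces, so it has at least $k$ faces. All inspections other than trials therefore number at most $C\#\Gamma$.

A failed trial inspects a new block of the cube, and a success reveals a new contour. Hence the procedure stops. Each trial succeeds with conditional probability at least $\eta$, and there are at most $\#\Gamma$ successes. The mean number of trials is thus at most $\E\#\Gamma/\eta$.
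\end{proof}

\end{document}
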